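\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\vf}{\varphi}
\newcommand{\oneb}{\bar{1}}
\newcommand{\Zb}{\bar{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Non-Spherical Obstruction Flat CR $3$-Manifolds]{Compact Obstruction Flat CR $3$-Manifolds Need Not Be Spherical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The CR obstruction density $\cO$ is the local invariant that prevents the Cheng--Yau solution of Fefferman's equation from being smooth up to the boundary. Curry and Ebenfelt proved that the standard CR $3$-sphere is rigid among solutions of $\cO\equiv0$, and asked whether this equation has any compact non-spherical solution. We show that it has such solutions in dimension three. They are smooth and embeddable, and they occur on every circle bundle of Euler number $-d$ over a surface of genus $g$ with $1\le d\le g-2$, as well as on infinitely many integral homology spheres. We also extend the rigidity theorem from the sphere to all compact quotients of the sphere and of the Heisenberg group, and to circle bundles with $d>4g-4$. It follows that a compact Sasakian space form is obstruction flat rigid, together with all of its finite covers, exactly when its Tanaka--Webster curvature is nonnegative.
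\end{abstract}

\maketitle

\section{Introduction and Main Results}

The subject of this paper is the equation $\cO\equiv 0$ on a compact CR $3$-manifold. All our CR manifolds are smooth, connected and strictly pseudoconvex. On a bounded strictly pseudoconvex domain in $\mathbb{C}^n$, the Cheng--Yau solution \cite{CY} of Fefferman's Monge--Amp\`ere equation \cite{F} has a boundary expansion containing logarithms \cite{LM}. Graham \cite{Ga,Gb} showed that the logarithms all disappear precisely when one local invariant of the boundary vanishes. This invariant, the \emph{obstruction density} $\cO$, makes sense on abstract CR manifolds, and those with $\cO\equiv0$ are called \emph{obstruction flat}. In dimension three, $\cO$ is also a nonzero multiple of the boundary value of the logarithmic coefficient in the Bergman kernel \cite{Gb}, and it represents the Bach tensor of the Fefferman metric (see \cite{CE}).

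A \emph{spherical} CR manifold, meaning one locally equivalent to the unit sphere, is obstruction flat. The converse fails locally \cite{Ga}, and it fails for compact manifolds of dimension at least five (see \cite{EXX}). For compact $3$-manifolds the earlier results all support the converse. It holds in the presence of a transverse symmetry \cite{E}, or indeed of any infinitesimal symmetry \cite{CE1}. It also holds for hypersurfaces of $\mathbb{C}^2$ in a large $C^1$ neighborhood of the sphere \cite{CE2}, and for real ellipsoids \cite{GKLS}. The work closest to ours is that of Curry and Ebenfelt \cite{CE}, who proved that an obstruction flat CR structure on $S^3$ close to the standard one is equivalent to it, with no assumption of embeddability. They raised the question whether compact non-spherical solutions exist at all. Our main result answers it.

\begin{theorem}\label{thm:main}
There are compact embeddable CR $3$-manifolds that are obstruction flat and not spherical. Each of the following manifolds carries uncountably many pairwise inequivalent such structures:
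\begin{enumerate}
\item the circle bundle of Euler number $-d$ over a closed oriented surface of genus $g$, for $1\le d\le g-2$;
\item the Brieskorn homology sphere $\Sigma(2,3,6m+1)$, for $m\ge2$.
\end{enumerate}
\end{theorem}

\begin{remark}
An embeddable compact CR $3$-manifold bounds a strictly pseudoconvex domain in a smooth projective surface \cite{L}, and the singularity of the Bergman kernel is locally determined \cite{BS}. We therefore obtain domains in projective surfaces whose boundary is not spherical, although the logarithmic coefficient of the Bergman kernel vanishes on it. Thus the strong Ramadanov conjecture (see \cite{CE1,GKLS}) does not extend from $\mathbb{C}^2$ to complex surfaces.
\end{remark}

The examples are small deformations of spherical structures. By a \emph{Sasakian space form} we shall mean a compact pseudohermitian $3$-manifold $(M,H,J,\theta)$ with vanishing torsion, periodic Reeb flow and constant Tanaka--Webster curvature $R$, scaled so that $R\in\{2,0,-2\}$. The cases $R=2$ and $R=0$ are the compact quotients of the sphere and of the Heisenberg group. We call $M$ \emph{rigid} if every obstruction flat CR structure in some $C^\infty$ neighborhood of $J$, embeddable or not, is spherical. If $L$ is a holomorphic line bundle of positive degree over a compact Riemann surface $\Sigma$, then the unit circle bundle $M(\Sigma,L)\subset L^{-1}$ of a metric of constant curvature is a Sasakian space form. We write $K$ for the canonical bundle of $\Sigma$.

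\begin{theorem}\label{thm:dichotomy}
Every Sasakian space form with $R\ge0$ is rigid. If $\Sigma$ has genus $g\ge2$ and $L$ has degree $d\geq 1$, then the following hold.
\begin{enumerate}
\item If $H^0(K^2L^{-1})=0$, and in particular if $d>4g-4$, then $M(\Sigma,L)$ is rigid.
\item If $d\le g-2$, then $M(\Sigma,L)$ is a $C^\infty$ limit of embeddable, non-spherical, obstruction flat CR structures.
\end{enumerate}
\end{theorem}

For $M=S^3$ the first assertion is the main theorem of \cite{CE}, stated in the $C^\infty$ topology. Up to finite covers we get a complete classification.

\begin{corollary}\label{cor:covers}
All finite covers of a Sasakian space form are rigid if and only if $R\ge0$.
\end{corollary}

We do not settle the strong Ramadanov conjecture for domains in $\mathbb{C}^2$ itself. Nor do we decide whether $M(\Sigma,L)$ is rigid when $d\ge g-1$ and $H^0(K^2L^{-1})\neq0$; see Remark~\ref{rem:sharp}.

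We take two ideas from \cite{CE}. One is to solve the equation first modulo a cokernel. The other is to study the quadratic part of $\int\cO\,\theta\wedge d\theta$ on the solutions of the linearized equation. On the sphere this quadratic form is definite, and our rigidity proof follows the scheme of \cite{CE}. For $R<0$ we find that it can be indefinite. This alone does not give solutions, because the cokernel of the linearized equation has infinite dimension. The main new step disposes of the whole cokernel except the constants. We use deformation tensors with only nonnegative Fourier modes, a class familiar from the embedding problem \cite{BE,Ep,B}, and we require the Cartan tensor to have no large positive modes. The large negative modes of $\cO$ then vanish identically. Since $\cO$ is real, so do its large positive modes.

Sections~\ref{sec:prelim} and~\ref{sec:def} fix notation and give the deformation formulae, and Section~\ref{sec:linear} diagonalizes the linearized Cartan tensor. Section~\ref{sec:algebra} introduces Banach spaces of smooth sections. In Section~\ref{sec:partial} we use them to construct structures with constant $\cO$, and in Section~\ref{sec:examples} we make the constant zero. The rigidity statements are proved in Section~\ref{sec:rigidity}.

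\section{Pseudohermitian Structures and Sasakian Space Forms}\label{sec:prelim}

We use the conventions of \cite{CE1,CE}. For an admissible coframe we have $d\theta=ih_{1\oneb}\theta^1\wedge\theta^{\oneb}$ and $d\theta^1=\theta^1\wedge\omega_1{}^1+A_{\oneb}{}^1\theta\wedge\theta^{\oneb}$. The Cartan tensor and the obstruction density are
\begin{align}
Q_{11}&=-\tfrac16\nabla_1\nabla_1R-\tfrac i2RA_{11}+\nabla_0A_{11}+\tfrac{2i}3\nabla_1\nabla^1A_{11},\label{eq:Q}\\
3\cO&=\nabla^1\nabla^1Q_{11}-iA^{11}Q_{11}.\label{eq:O}
\end{align}
The structure is spherical if and only if $Q_{11}=0$. The Bianchi identity for the Cartan tensor states that \emph{$\cO$ is real} \cite{CL90}, \cite[\S3]{CE1}.

From now on $(M,H,J,\theta)$ is a Sasakian space form. It is spherical by \eqref{eq:Q}. For $j\in\mathbb{Z}$ let $E_j$ be the space of smooth sections of $(T^{1,0}M)^{\otimes j}$. The Levi form identifies $\overline{E_j}$ with $E_{-j}$. We write $\ip{u}{v}=\int_M u\bar v\,\theta\wedge d\theta$, and $\|\cdot\|$ for the associated norm. In a unitary frame put
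\[
Z=\nabla_1:E_j\to E_{j-1},\qquad \Zb=\nabla_{\oneb}:E_j\to E_{j+1},\qquad N=-i\nabla_0:E_j\to E_j .
\]
Then $Z^*=-\Zb$ and $N^*=N$, and the Ricci identities become
\begin{equation}\label{eq:comm}
Z\Zb-\Zb Z=N+jR\quad\text{on }E_j,\qquad [N,Z]=[N,\Zb]=0 .
\end{equation}

Since the torsion vanishes, $\nabla_0$ is the Lie derivative along the Reeb field. Let $2\pi/\nu$ be the least period of the Reeb flow. Each $u\in E_j$ has a Fourier expansion $u=\sum_{k\in\mathbb{Z}}u_k$ with $Nu_k=k\nu u_k$. We call $u_k$ the \emph{mode} $k$ of $u$, and denote the space of such sections by $E_{j,k}$. Sections of mode $0$ are called \emph{invariant}. Modes add under products and change sign under conjugation.

The orbit space $\Sigma$ is an orbifold Riemann surface, and $M$ is the unit circle bundle in $L^{-1}$ for a positive orbifold line bundle $L$. The space $E_{j,k}$ consists of the smooth sections of $K^{-j}L^k$, and $\Zb$ acts on it as $\bar\partial$. Hence
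\begin{equation}\label{eq:kernels}
\ker \Zb\cap E_{j,k}=H^0(K^{-j}L^k),\qquad \ker Z\cap E_{j,k}=\overline{H^0(K^{j}L^{-k})}.
\end{equation}
By \eqref{eq:comm}, the degree of $K^{-j}L^k$ is a fixed positive multiple of $k\nu+jR$. In particular
\begin{equation}\label{eq:nu}
\nu=2\deg L/\deg K\qquad\text{when }R=-2 .
\end{equation}
For $M(\Sigma,L)$ with $g\geq2$ this reads $\nu=d/(g-1)$.

\section{Deformations of a Sasakian Space Form}\label{sec:def}

By Gray's stability theorem \cite{Gr} we may keep $H$ fixed, and we also fix $\theta$. A CR structure near $J$ is then given by a \emph{deformation tensor} $\vf\in E_2$ with $|\vf|<1$, its antiholomorphic tangent bundle being spanned by
\[
\tilde Z_{\oneb}=Z_{\oneb}+\vf Z_1 .
\]
(Our $\vf$ is the conjugate of the one in \cite{CE}.) Tildes refer to the deformed structure in this frame. We write $\cO(\vf)$ for its obstruction density, and
\[
q(\vf)=\tilde Q^{11}\in E_2
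\]
for its Cartan tensor. Both maps commute with the Reeb flow.

The form $\omega_1{}^1+iR\theta$ is closed, so locally there is a unitary frame with $\omega_1{}^1=-iR\theta$ and $d\theta^1=-iR\,\theta^1\wedge\theta$. The structure equations of the deformed structure are solved from exactly these data in \cite[\S4]{CE}. The result is
\begin{equation}\label{eq:tilde}
\tilde h_{1\oneb}=1-|\vf|^2,\qquad \tilde\omega_{\oneb}{}^{\oneb}(\tilde Z_{\oneb})=Z\vf,\qquad \tilde A_{\oneb\oneb}=-iN\vf,
\end{equation}
and
\begin{equation}\label{eq:Rtilde}
\tilde R=R-Z^2\vf-\Zb^2\bar\vf+\text{terms at least quadratic in }\vf .
\end{equation}

\begin{lemma}[cf.\ {\cite[Lemmas 4.2 and 4.4]{CE}}]\label{lem:form}
The quantities $q(\vf)$ and $\cO(\vf)$ are polynomials with constant coefficients in $(1-|\vf|^2)^{-1}$ and the $Z,\Zb$ derivatives of $\vf,\bar\vf$ of order at most $4$ and at most $6$, respectively.
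\end{lemma}

\begin{proof}
The frame above has constant structure functions, and by \eqref{eq:comm} a Reeb derivative counts as two $Z,\Zb$ derivatives. So the horizontal components of $\tilde\omega_1{}^1$ are polynomials of the stated kind of order $1$, while its Reeb component, $\tilde A_{11}$ and $\tilde R$ have order $2$. Now apply \eqref{eq:Q} and \eqref{eq:O}. The frame is unique up to a constant rotation. Averaging over these rotations leaves only monomials of the correct tensor type, and these are globally defined.
\end{proof}

The operator in the next lemma is the one describing the action of contact vector fields on CR structures \cite{CL90}. What matters for us is that $\bar\vf$ does not occur in it.

\begin{lemma}\label{lem:pairing}
For $f\in E_0$ let
\begin{equation}\label{eq:D}
D_\vf f=\Zb^2f+\Zb(\vf Zf)+\vf Z\Zb f-(Z\vf)\Zb f+\vf^2Z^2f-(N\vf)f .
\end{equation}
Then
\begin{equation}\label{eq:pairing}
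3\int_M\cO(\vf)f\,\theta\wedge d\theta=\ip{D_\vf f}{q(\vf)} .
\end{equation}
In particular, as in \cite[Lemma 4.3]{CE},
\begin{equation}\label{eq:total}
3\int_M\cO(\vf)\,\theta\wedge d\theta=-\ip{N\vf}{q(\vf)} .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:O} we have $3\cO=(\tilde\nabla_{\oneb}\tilde\nabla_{\oneb}-i\tilde A_{\oneb\oneb})\tilde Q^{\oneb\oneb}$, and $\tilde Q^{\oneb\oneb}=\bar q$. Integrating by parts twice gives \eqref{eq:pairing} with $D_\vf f=\tilde\nabla_{\oneb}\tilde\nabla_{\oneb}f-i\tilde A_{\oneb\oneb}f$. By \eqref{eq:tilde} this equals
\[
\big(\Zb+\vf Z-(Z\vf)\big)(\Zb+\vf Z)f-(N\vf)f,
\]
which expands to \eqref{eq:D}.
\end{proof}

On each $E_j$ let $a=-\Zb Z=Z^*Z$. On $E_2$ let $b=\Zb^2Z^2$. By \eqref{eq:comm},
\begin{equation}\label{eq:b}
b=a(a+N+R).
\end{equation}

\begin{lemma}\label{lem:lin}
The linearizations of $q$ and $3\cO$ at $\vf=0$ are $\cL$ and $Z^2\cL$, where
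\begin{equation}\label{eq:L}
\cL\vf=\Lambda\vf+\tfrac16\Zb^4\bar\vf,\qquad \Lambda=\tfrac16(a+3N)(a+2N+R).
\end{equation}
\end{lemma}

\begin{proof}
Substituting \eqref{eq:tilde} and \eqref{eq:Rtilde} in the conjugate of \eqref{eq:Q} gives the formula of \cite{CL90},
\[
\cL\vf=\tfrac16\Zb^2(Z^2\vf+\Zb^2\bar\vf)+\big(\tfrac12RN+N^2+\tfrac23aN\big)\vf .
\]
By \eqref{eq:b} this is \eqref{eq:L}. The statement about $\cO$ follows from \eqref{eq:pairing}, since $q(0)=0$ and $\cO$ is real.
\end{proof}

\section{The Linear Theory via Fourier Decomposition}\label{sec:linear}

On $E_j$ define
\[
\Delta=-\tfrac12(Z\Zb+\Zb Z)+N^2+jN+\tfrac12j^2R=a+N^2+(j-\tfrac12)N+\tfrac12j(j-1)R .
\]
This operator is elliptic and self-adjoint. By \eqref{eq:comm} it commutes with $Z$, $\Zb$, $N$ and conjugation. So $E_j$ has a complete orthogonal system of joint eigenvectors of $(a,N)$. We denote their eigenvalues by $(\alpha,n)$, where $\alpha\ge0$ and $n\in\nu\mathbb{Z}$. A bounded set contains only finitely many eigenvalues $(\alpha,n)$, each of finite multiplicity. We use the same letter for a function of $(a,N)$ and for its value at $(\alpha,n)$.

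If $u\in E_j$ has eigenvalue $(\alpha,n)$, then \eqref{eq:comm} gives
\begin{equation}\label{eq:ladder}
\begin{aligned}
\|Zu\|^2&=\alpha\|u\|^2, & aZu&=(\alpha+n+(j-1)R)Zu,\\
\|\Zb u\|^2&=(\alpha-n-jR)\|u\|^2,\quad & a\Zb u&=(\alpha-n-jR)\Zb u .
\end{aligned}
\end{equation}
The Folland--Stein norm $\|u\|_s$ is the sum of $\|Wu\|$ over all words $W$ of length at most $s$ in $Z,\Zb$. Put $\Gamma=1+a+|N|$. By \eqref{eq:ladder}, $\|u\|_1$ is equivalent to $\|\Gamma^{1/2}u\|$. Moreover $Z$ and $\Zb$ take distinct eigenspaces to distinct eigenspaces and change $\Gamma$ by a bounded factor. By induction,
\begin{equation}\label{eq:FS}
\|u\|_s\ \text{ is equivalent to }\ \|\Gamma^{s/2}u\| .
\end{equation}
Below, $c$ and $C$ denote positive constants that may change from line to line.

\begin{lemma}\label{lem:types}
Each eigenvalue $(\alpha,n)$ on $E_2$, with $n=k\nu$, satisfies $\alpha\ge n+2R$ and is of one of three types.
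\begin{enumerate}
\item[(I)] $\alpha=0$. Then $\Lambda=n(n+R/2)$. This type occurs in mode $k$ if and only if $H^0(K^2L^{-k})\ne0$.
\item[(II)] $\alpha=-n-R>0$. Then $\Lambda=n(2n-R)/6$. This type occurs in mode $k$ if $n+R<0$ and $H^0(KL^{-k})\neq0$.
\item[(III)] $b>0$. Then $b\ge c\,\Gamma^2$.
\end{enumerate}
The kernel of $Z^2$ on $E_2$ is spanned by the eigenvectors of types \textup{(I)} and \textup{(II)}.
\end{lemma}

\begin{proof}
The first inequality comes from \eqref{eq:ladder}. The trichotomy and the last statement follow from \eqref{eq:b} and $b=(Z^2)^*Z^2$. The values of $\Lambda$ come from \eqref{eq:L}, and the criterion in (I) is \eqref{eq:kernels}. For the criterion in (II), take $0\neq u\in E_{1,k}$ with $Zu=0$. By \eqref{eq:ladder}, $\Zb u$ is nonzero and has $\alpha=-n-R$.

If $u$ is of type (III), then $Z^2u\ne0$, and $aZ^2u=(\alpha+2n+R)Z^2u$ by \eqref{eq:ladder}. So $\alpha+2n+R\ge0$. Together with $\alpha\ge n+2R$ this gives $\alpha\ge|n|-4$ and $\alpha+n+R\ge(\alpha+R)/2$. Hence $b\ge c\,\Gamma^2$ outside a bounded set. The finitely many remaining eigenvalues are covered by decreasing $c$.
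\end{proof}

\begin{lemma}\label{lem:Lambda}
Let $R=-2$. Then $|\Lambda|\ge c\,\Gamma^2$ at every eigenvalue $(\alpha,n)\neq(0,1)$ on $E_2$ with $n>0$.
\end{lemma}

\begin{proof}
Outside a bounded set this is clear from \eqref{eq:L}, so it suffices to see that $\Lambda\neq0$. If $\alpha=0$, then $\Lambda=n(n-1)\neq0$. If $\alpha>0$, then $b\ge0$ gives $\alpha+2n+R\ge n>0$, so $\Lambda>0$.
\end{proof}

Note that for $R=-2$ and $0<n<1$, the operator $\Lambda$ is negative on type (I) and positive on type (II). Our examples come from this difference in sign.

\begin{remark}
As a check on \eqref{eq:L}, the relations \eqref{eq:ladder} give $6\Lambda\Zb^2=\Zb^4Z^2$ on $E_0$. So $\cL$ annihilates the trivial deformations $i\Zb^2f$ with $f$ real, as it must. On $S^3$, types (I) and (II) are the conjugates of the spaces $H_{p,0}$ and $H_{p,1}$ of \cite{CE}, with $\Lambda=(p+3)(p+4)$ and $\Lambda=\frac13(p+3)(p+4)$. The second value differs from the one in Lemma 6.2 of the April 2021 version of \cite{CE}, where $Z_1Z_{\oneb}$ enters with the opposite sign. Both values are positive and of order $p^2$, which is all that is used there.
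\end{remark}

\section{An Algebra of Smooth Sections}\label{sec:algebra}

To avoid a separate regularity argument, we apply the implicit function theorem in Banach spaces consisting of smooth sections. Only finitely many $E_j$ occur in our formulae, and we restrict $j$ to a fixed finite range containing them. Given numbers $0<c_p\le1/p!$, let $\cA^s(E_j)$ be the space of $u\in E_j$ for which
\[
\|u\|_{\cA^s}=\sum_{p\ge0}c_p\|\Delta^pu\|_s=\sum_{|W|\le s}\|Wu\|_{\cA^0}
\]
is finite. Since $\Delta$ is elliptic, this is a Banach space continuously embedded in $C^\infty$. It contains the eigenvectors of $\Delta$. If an operator $P$ commutes with $\Delta$, then
\begin{equation}\label{eq:transfer}
\|Pu\|_t\le C\|u\|_s\ \text{ for all }u\quad\Longrightarrow\quad \|Pu\|_{\cA^t}\le C\|u\|_{\cA^s}\ \text{ for all }u .
\end{equation}
In particular, conjugation and the projections onto sums of joint eigenspaces are bounded on $\cA^s$.

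\begin{lemma}\label{lem:algebra}
The $c_p$ can be chosen so that $\|uv\|_{\cA^s}\le C\|u\|_{\cA^s}\|v\|_{\cA^s}$ for $0\le s\le 8$.
\end{lemma}

\begin{proof}
By the Leibniz rule it is enough to treat $s=0$. The operators $\Delta$ on the various $E_j$ have the same scalar principal symbol. So for $p\ge1$,
\[
\Delta^p(uv)-u\Delta^pv-v\Delta^pu
\]
is a bilinear differential expression of total order at most $2p$, and of order at most $2p-1$ in each factor. By the Gagliardo--Nirenberg--Moser product inequality \cite[Ch.~13, \S3]{T}, its $L^2$ norm is at most
\[
C_p\big(\|u\|_{C^1}\|v\|_{H^{2p-1}}+\|v\|_{C^1}\|u\|_{H^{2p-1}}\big),
\]
where $H^r$ is the ordinary Sobolev space. Ellipticity and interpolation give $C_p\|v\|_{H^{2p-1}}\le\|\Delta^pv\|+C_p'\|v\|$. Thus there are constants $B_p\geq 0$ with
\[
\|\Delta^p(uv)\|\le2\|u\|_{C^1}\|\Delta^pv\|+2\|v\|_{C^1}\|\Delta^pu\|+B_p\|u\|_{C^1}\|v\|_{C^1},
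\]
and this also holds for $p=0$. Take $c_p=1/(p!\,(1+B_p))$, sum over $p$, and use $\|u\|_{C^1}\le C\|u\|_{\cA^0}$.
\end{proof}

We fix such a sequence. By Lemmas~\ref{lem:form} and~\ref{lem:algebra}, the maps
\[
q:\cA^6(E_2)\to\cA^2(E_2),\qquad \cO:\cA^6(E_2)\to\cA^0(E_0)
\]
are defined and real analytic near $0$.

\section{Partial Solvability}\label{sec:partial}

In this section $R=-2$. We begin with the observation on which the construction rests.

\begin{lemma}\label{lem:key}
Let $\ell\geq 0$. If $\vf_k=0$ for all $k<0$ and $q(\vf)_k=0$ for all $k>\ell$, then $\cO(\vf)_k=0$ whenever $|k|>\ell$.
\end{lemma}

\begin{proof}
Let $k>\ell$ and $f=\cO(\vf)_k$. By \eqref{eq:D}, $D_\vf f$ has only modes $\ge k$, so it is orthogonal to $q(\vf)$. Since $\cO(\vf)$ is real, $\cO(\vf)_{-k}=\bar f$. Hence \eqref{eq:pairing} reads $3\|f\|^2=0$.
\end{proof}

Suppose now that $\ell\ge1$ is an integer such that
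\begin{equation}\label{eq:hyp}
\ell\nu\le1,\qquad H^0(L^k)=0\ \text{ for }1\le k\le\ell,\qquad k\nu\ne1\ \text{ for }k>\ell .
\end{equation}
Let $\cH_k=\ker Z^2\cap E_{2,k}$ and $\cH=\cH_1\oplus\dots\oplus\cH_\ell$. By Lemma~\ref{lem:types}, $\cH$ is finite dimensional.

\begin{theorem}\label{thm:partial}
Assume \eqref{eq:hyp}. There is a real analytic map $x\mapsto\vf(x)=x+O(|x|^2)$ from a neighborhood of $0$ in $\cH$ to $\cA^6(E_2)$ such that $\vf(x)$ has only nonnegative modes and $\cO(\vf(x))$ is a constant function on $M$.
\end{theorem}

\begin{proof}
Let $V^s\subset\cA^s(E_0)$ consist of the real invariant functions of mean zero. On invariant functions, \eqref{eq:comm} gives
\[
Z^2\Zb^2=\Zb^2Z^2=a(a+2)=:P .
\]
This operator is real, and its kernel is the constants. By \eqref{eq:FS} and \eqref{eq:transfer}, $P^2:V^8\to V^0$ is an isomorphism. In particular $\Zb^2$ maps $V^8$ isomorphically onto a closed subspace of $\cA^6(E_2)$. Define real Banach spaces
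\begin{align*}
X&=\{\vf\in\cA^6(E_2):\ \vf_k=0\text{ for }k<0,\ \ \vf_0\in\Zb^2V^8\},\\
Y&=V^0\oplus\bigoplus_{k=1}^{\ell}\big(\cA^0(E_0)\cap E_{0,k}\big)\oplus\{u\in\cA^2(E_2):u_k=0\text{ for }k\le\ell\}.
\end{align*}
Let $\mu(\vf)$ be the mean value of $\cO(\vf)$, and define a real analytic map $F:X\to Y$ near $0$ by
\[
F(\vf)=\Big(\cO(\vf)_0-\mu(\vf),\ \cO(\vf)_1,\dots,\cO(\vf)_\ell,\ \sum_{k>\ell}q(\vf)_k\Big).
\]
Then $F(0)=0$. If $F(\vf)=0$, then $\cO(\vf)\equiv\mu(\vf)$, by Lemma~\ref{lem:key} and the reality of $\cO$.

We claim that $dF(0)$ vanishes on $\cH$ and maps $X\cap\cH^\perp$ isomorphically onto $Y$. For $\vf\in X$ the term $\Zb^4\bar\vf$ in \eqref{eq:L} has no positive modes. So $dF(0)$ preserves modes, and there are three cases.

\emph{Mode $0$.} Here $\Lambda=b/6$. For $\vf=\Zb^2h$ with $h\in V^8$ we get $\cL\vf=\frac13\Zb^2Ph$, and so $Z^2\cL\vf=\frac13P^2h$. This is an isomorphism onto $V^0$.

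\emph{Modes $1\le k\le\ell$.} Here $dF(0)=\frac13Z^2\Lambda$, which vanishes on $\cH_k$. We have $H^0(L^k)=0$ by hypothesis, and $H^0(K^{-1}L^k)=0$ because $k\nu-2<0$. So $\Zb^2$ is injective on $E_{0,k}$ by \eqref{eq:kernels}. Its adjoint $Z^2$ therefore maps each eigenspace of $\Delta$ in $E_{2,k}\cap\cH_k^\perp$ bijectively to the corresponding eigenspace in $E_{0,k}$, and every eigenspace in $E_{0,k}$ arises in this way. On $E_{2,k}\cap\cH_k^\perp$, Lemmas~\ref{lem:types} and~\ref{lem:Lambda} give $\|Z^2\Lambda u\|\ge c\|u\|_6$. Thus $Z^2\Lambda$ has an inverse there, which is bounded from $\cA^0$ to $\cA^6$ by \eqref{eq:transfer}.

\emph{Modes $k>\ell$.} Here $dF(0)=\Lambda$ and $n\neq1$. By Lemma~\ref{lem:Lambda}, \eqref{eq:FS} and \eqref{eq:transfer}, $\Lambda^{-1}$ is bounded from $\cA^2$ to $\cA^6$ on the sum of all these modes.

This proves the claim. The analytic implicit function theorem now gives $\vf(x)\in X$ with $F(\vf(x))=0$ and $\vf(x)=x+O(|x|^2)$.
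\end{proof}

That small deformations with nonnegative modes are embeddable is due to Burns and Epstein \cite{BE} on the sphere and to Epstein \cite{Ep} on circle bundles. We include the argument in order to cover orbifold bases.

\begin{lemma}\label{lem:embed}
If $\vf$ is sufficiently small in $\cA^0(E_2)$ and has only nonnegative modes, then the corresponding CR structure is embeddable.
\end{lemma}

\begin{proof}
Homogeneous generators $z_1,\dots,z_r$ of the ring $\bigoplus_{k\geq0}H^0(L^k)$ embed $(M,J)$ in $\mathbb{C}^r\setminus\{0\}$ \cite{P}. For any $p\geq 1$, the functions $z_i^p$ and $z_i^pz_j$ together also give an embedding. So $(M,J)$ is embedded by finitely many CR functions $h$, each lying in a single mode with $n\ge3$. These are eigenvectors of $\Delta$.

On the modes of $E_1$ with $n\ge3$ we have $\alpha\ge n-2\ge n/3$ by \eqref{eq:ladder}. Hence on these modes $G=-Za^{-1}$ is bounded from $\cA^0$ to $\cA^1$, and $\Zb G=1$. Multiplication by $\vf$ preserves the condition $n\geq 3$, so $1+\vf ZG$ can be inverted by a Neumann series. The function
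\[
h_\vf=h-G(1+\vf ZG)^{-1}(\vf Zh)
\]
satisfies $(\Zb+\vf Z)h_\vf=0$, and it tends to $h$ in $C^\infty$ as $\vf\to0$. The $h_\vf$ therefore embed the deformed structure when $\vf$ is small.
\end{proof}

\section{Non-Spherical Solutions}\label{sec:examples}

\begin{theorem}\label{thm:existence}
Let $M$ be a Sasakian space form with $R=-2$ satisfying \eqref{eq:hyp}. Suppose that there are $k_-,k_+\in\{1,\dots,\ell\}$, not necessarily distinct, with
\begin{equation}\label{eq:hyp2}
k_-\nu<1,\qquad H^0(K^2L^{-k_-})\ne0,\qquad H^0(KL^{-k_+})\neq0 .
\end{equation}
Then there is a smooth family $J_t$, $|t|<\epsilon$, of embeddable obstruction flat CR structures on $(M,H)$ such that $J_0=J$ and $J_t$ is not spherical for $t\ne0$. Uncountably many of the $J_t$ are pairwise inequivalent.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:types} there are eigenvectors $x_-\in\cH_{k_-}$ of type (I) and $x_+\in\cH_{k_+}$ of type (II). They are orthogonal. With $n_\pm=k_\pm\nu$, they satisfy
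\[
\Lambda x_-=n_-(n_--1)\,x_-,\qquad \Lambda x_+=\tfrac13n_+(n_++1)\,x_+ .
\]
Since $0<n_-<1$ and $n_+>0$, we can scale them so that $\ip{Nx_\pm}{\Lambda x_\pm}=\pm1$.

Let $\vf(x)$ be as in Theorem~\ref{thm:partial}. For $x\in\cH$ we have $\Zb^2\bar x=0$, so $q(\vf(x))=\Lambda x+O(|x|^2)$. By \eqref{eq:total},
\[
S(x):=3\int_M\cO(\vf(x))\,\theta\wedge d\theta=-\ip{Nx}{\Lambda x}+O(|x|^3).
\]
Hence the real valued function $t^{-2}S(t(x_-+sx_+))$ of $(t,s)\in\mathbb{R}^2$ extends analytically across $t=0$, where it equals $1-s^2$. By the implicit function theorem it vanishes along an analytic curve $s=s(t)$ with $s(0)=1$.

Let $J_t$ be the structure with deformation tensor $\vf\big(t(x_-+s(t)x_+)\big)$. Its obstruction density is constant and has integral zero, so it vanishes. Its Cartan tensor is $t\Lambda(x_-+x_+)+O(t^2)$, which is not identically zero for small $t\neq0$. It is embeddable by Lemma~\ref{lem:embed}.

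Finally, replacing $\theta$ by $e^{\Upsilon}\theta$ multiplies the pointwise norm $|Q|$ by $e^{-2\Upsilon}$ \cite[\S3]{CE1}. So $\int_M|Q|\,\theta\wedge d\theta$ is a CR invariant. Along $J_t$ it is continuous and vanishes only at $t=0$, so it takes uncountably many values.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}(1) and~\ref{thm:dichotomy}(2)]
Let $1\le d\le g-2$, so that $\nu=d/(g-1)<1$. Put $\ell=\lfloor(g-1)/d\rfloor$. Then $\ell\nu\le1$, and $k\nu>1$ for $k>\ell$.

For $1\le k\le\ell$, the effective classes form a subvariety of dimension $kd<g$ in $\mathrm{Pic}^{kd}(\Sigma)$, and $L\mapsto L^k$ is a finite covering $\mathrm{Pic}^d(\Sigma)\to\mathrm{Pic}^{kd}(\Sigma)$. Hence \eqref{eq:hyp} holds for $L$ in a dense open subset of $\mathrm{Pic}^d(\Sigma)$. By Riemann--Roch,
\[
\dim H^0(K^2L^{-1})\ge3g-3-d>0,\qquad\dim H^0(KL^{-1})\ge g-1-d>0 .
\]
So \eqref{eq:hyp2} holds with $k_-=k_+=1$, and Theorem~\ref{thm:existence} applies to all such $L$.

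An arbitrary $L$ of degree $d$ is a limit of such bundles $L_i$. The CR manifold $M(\Sigma,L_i)$ is obtained from $M(\Sigma,L)$ by adding to $\theta$ the pullback of a harmonic $1$-form on $\Sigma$, and lifting the complex structure of $\Sigma$ to the new contact distribution. These $1$-forms can be chosen to tend to zero, so the CR structures converge in $C^\infty$. A diagonal sequence completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Let $r=6m+1$ with $m\ge2$. The normal surface $\{x^2+y^3+z^r=0\}\subset\mathbb{C}^3$ has a $\mathbb{C}^*$ action with weights $(3r,2r,6)$, and its link is $\Sigma(2,3,r)$. The complement of the origin is the complement of the zero section in an orbifold line bundle $L^{-1}$, and $H^0(L^k)$ is the part of weight $k$ in the coordinate ring.

The $2$-form $dy\wedge dz/x$ is holomorphic and nowhere zero away from the origin, and it has weight $6-r$. Hence $K\cong L^{r-6}$, and the base orbifold is hyperbolic. The circle bundle of a constant curvature metric is thus a Sasakian space form with $R=-2$ diffeomorphic to the link. By \eqref{eq:nu} it has $\nu=2/(r-6)$.

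Take $\ell=2$. As $r-6$ is odd and at least $7$, we have $2\nu<1$, and $k\nu\neq1$ for all $k$. There are no functions of weight $1$ or $2$, so \eqref{eq:hyp} holds. The monomial $z^{m-1}$ has weight $r-7$. It is therefore a nonzero section of $KL^{-1}$, and its square is a nonzero section of $K^2L^{-2}$. Theorem~\ref{thm:existence} applies with $k_+=1$ and $k_-=2$.
\end{proof}

\section{General Rigidity Result}\label{sec:rigidity}

\begin{theorem}\label{thm:rigidity}
Let $M$ be a Sasakian space form. Suppose either that $R\ge0$, or that $R=-2$, $\nu\ge2$ and $H^0(K^2L^{-k})=0$ for all $k\ge1$. Then $M$ is rigid.
\end{theorem}

We use the slice theorem of Cheng and Lee \cite[Theorems A and B]{CL95} in the following form. Parametrize the CR structures on $(M,H)$ near $J$ as $(1+\frac12\operatorname{tr}\mathsf{E}^2)^{1/2}J+\mathsf{E}$, where $\mathsf{E}$ is an endomorphism of $H$ anticommuting with $J$. Given a $C^\infty$ neighborhood $U$ of $0$, every CR structure on $(M,H)$ sufficiently $C^\infty$ close to $J$ is contact equivalent to one for which $\mathsf{E}$ lies in $U$ and is $L^2$ orthogonal to the Lie derivatives of $J$ along contact vector fields.

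In our notation, $\mathsf{E}$ corresponds to $\psi=\vf/(1-|\vf|^2)$, and the Lie derivatives correspond to $i\Zb^2f$ with $f$ real. So the slice condition is
\begin{equation}\label{eq:gauge}
\im Z^2\psi=0 .
\end{equation}
All we use about the parametrization is that $\vf=\chi(|\psi|^2)\psi$, with $\chi$ smooth and $\chi(0)=1$. If $Z^2u$ is real, then $\Zb^4\bar u=bu$. Hence $\cL u=\Lambda'u$ for such $u$, where $\Lambda'=\Lambda+b/6$.

\begin{lemma}\label{lem:coercive}
Under the hypotheses of Theorem~\ref{thm:rigidity}, every eigenvalue on $E_2$ with $n\neq0$ satisfies $\Lambda'\ge c\,\Gamma^2$. Those of types \textup{(I)} and \textup{(II)} also satisfy $-n\Lambda'\ge c\,\Gamma^3$.
\end{lemma}

\begin{proof}
By \eqref{eq:b} and \eqref{eq:L},
\[
12\Lambda'=(2\alpha+3n+R)^2+3n^2-R^2 .
\]
The quadratic part in $(\alpha,n)$ is positive definite, so for the first claim it suffices to show that $\Lambda'>0$. This is clear if $3n^2>R^2$, which covers $R=0$ and $R=-2$. If $R=2$ and $3n^2\le4$, then $\alpha\ge n+4$ gives $2\alpha+3n+2\ge5n+10>2$, and again $\Lambda'>0$.

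For types (I) and (II) we have $\alpha\le|n|+2$ and $|n|\ge\nu$, so $\Gamma\le C|n|$. It remains to see that $n<0$. If $R\ge0$, then $n\le-2R$ in type (I) and $n<-R$ in type (II). If $R=-2$, then type (I) with $n>0$ is excluded by hypothesis, and type (II) requires $n<2\le\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Regard $q$ and $\cO$ as functions of $\psi$; their linearizations at $0$ are unchanged. Suppose that $\cO(\psi)=0$, that \eqref{eq:gauge} holds, and that $\delta=\|\psi\|_{C^{10}}$ is small. Write $\psi=\psi_0+u$, where $\psi_0$ is the invariant part. Then $Z^2u$ is real, so $\cL u=\Lambda'u$. We show that $u=0$, by comparing $\psi$ with $\psi_0$.

For all $\xi\in E_2$ and $f\in E_0$ we have
\begin{align}
|\ip{q(\psi)-q(\psi_0)-\Lambda'u}{\xi}|&\le C\delta\|u\|_3\|\xi\|_1,\label{eq:err1}\\
|\ip{3\cO(\psi)-3\cO(\psi_0)-Z^2\Lambda'u}{f}|&\le C\delta\|u\|_3\|f\|_3 .\label{eq:err2}
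\end{align}
Indeed, the first difference equals $\int_0^1\big(dq(\psi_0+tu)-dq(0)\big)u\,dt$. By Lemma~\ref{lem:form}, this is a linear differential operator of order $4$ in $Z,\Zb$ applied to $u$ and $\bar u$, with coefficients that are $O(\delta)$ in $C^3$. One integration by parts gives \eqref{eq:err1}. For \eqref{eq:err2} the order is $6$, and we integrate by parts up to three times.

Split $u=v+w$, with $v\in\ker Z^2$ and $w\perp\ker Z^2$. Take $f=Z^2\Gamma^{-1}w$ in \eqref{eq:err2}. Then $\|f\|_3\le C\|w\|_3$. Also $f$ has no invariant part, so it is orthogonal to $\cO(\psi_0)$. By Lemmas~\ref{lem:types} and~\ref{lem:coercive},
\[
c\|w\|_3^2\le\ip{b\Lambda'w}{\Gamma^{-1}w}=\ip{Z^2\Lambda'u}{f}\le C\delta\|u\|_3\|w\|_3 .
\]
Thus
\begin{equation}\label{eq:w}
\|w\|_3\le C\delta\|u\|_3 .
\end{equation}

Next, $N\vf$ is orthogonal to $q(\psi)$ by \eqref{eq:total}. It is also orthogonal to $q(\psi_0)$, which is invariant. Since $N\psi=Nu$, the chain rule gives $\|N\vf-Nu\|_1\le C\delta\|u\|_3$. We take $\xi=N\vf$ in \eqref{eq:err1} and use the bound $|\ip{\Lambda'u}{\eta}|\le C\|u\|_3\|\eta\|_1$ with $\eta=N\vf-Nu$. This gives
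\[
|\ip{\Lambda'u}{Nu}|\le C\delta\|u\|_3^2 .
\]
On the other hand, Lemma~\ref{lem:coercive} gives $-\ip{\Lambda'u}{Nu}\ge c\|v\|_3^2-C\|w\|_3^2$. Together with \eqref{eq:w}, these inequalities yield $\|u\|_3^2\le C\delta\|u\|_3^2$. So $u=0$ when $\delta$ is small.

The deformed structure is therefore invariant, and we conclude as in \cite{E}. Its torsion vanishes by \eqref{eq:tilde}, so $\tilde Q_{11}=-\frac16\tilde\nabla_1\tilde\nabla_1\tilde R$ and $\tilde\nabla^1\tilde\nabla^1\tilde Q_{11}=0$. Multiplying the last equation by $\tilde R$ and integrating by parts gives $\tilde Q_{11}=0$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:dichotomy}]
The case $R\ge0$ is contained in Theorem~\ref{thm:rigidity}. If $g\geq 2$ and $H^0(K^2L^{-1})=0$, then $d\ge3g-3$ by Riemann--Roch. Hence $\nu\ge3$, and $K^2L^{-k}$ has negative degree for $k\ge2$. So Theorem~\ref{thm:rigidity} applies again.
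\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:covers}]
A finite cover of a Sasakian space form is a Sasakian space form with the same $R$, so it is rigid if $R\ge0$. If $R=-2$, the hyperbolic orbifold $\Sigma$ has a finite orbifold cover by a smooth surface $\Sigma'$ of genus at least $3$. The pullback of $L$ to $\Sigma'$ is a power of a line bundle $L'$ of degree $1$. Then $M(\Sigma',L')$ is a finite cover of $M$, and it is not rigid by Theorem~\ref{thm:dichotomy}(2).
\end{proof}

\begin{remark}\label{rem:sharp}
For deformations with only nonnegative modes, the bound $d\le g-2$ is sharp except possibly for the single value $d=g-1$. Indeed, if $d\ge g\geq 2$ then $\nu>1$, so $\Lambda\ge c\,\Gamma^2$ on all positive modes. For a small obstruction flat $\vf$ with only nonnegative modes, repeat the proof of Theorem~\ref{thm:rigidity} with $\psi=\vf$ and with $\Lambda$ in place of $\Lambda'$. Condition \eqref{eq:gauge} is not needed, because the terms arising from $\Zb^4\bar u$ have only negative modes and drop out of both pairings. Now $\ip{\Lambda v}{Nv}\ge c\|v\|_3^2$, and it follows as before that the structure is spherical.
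\end{remark}

\end{document}
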